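\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\ind}{\mathcal{I}}
\newcommand{\itet}{I_\Delta}
\newcommand{\jtet}{J_\Delta}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\tq}{\tilde q}
\newcommand{\tX}{\widetilde X}
\newcommand{\hX}{\widehat X}
\newcommand{\one}{\mathbf{1}}
\let\Im\relax \DeclareMathOperator{\Im}{Im}
\let\Re\relax \DeclareMathOperator{\Re}{Re}

\title{The $3$D index and state integrals}
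\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $3$D index of an ideal triangulation is a finite bilinear combination of its state integrals at the parameters $\tau$ and $-\tau$. The coefficients are integral Laurent polynomials in the modular dual variable, given by an explicit determinant. This is the relation between the two invariants predicted by the holomorphic block conjecture of Beem, Dimofte and Pasquetti. It holds for every triangulation with a strict angle structure, and for the Gang-Yonekura index of a closed Dehn filling whenever the defining sum converges absolutely. We also show that the matrix of descendant indices is invertible, with size the number of solutions of the generically deformed gluing equations, and that it is quantum modular.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Complex Chern-Simons theory has two well-studied partition functions that are computed from an ideal triangulation of a $3$-manifold. One is the $3$D index of Dimofte, Gaiotto and Gukov~\cite{DGG13,DGG14}. It is a $q$-series with integer coefficients, and can be written as a sum over normal surfaces~\cite{GHRS,GHHR}. The other is the state integral of Hikami, Dimofte and Andersen-Kashaev~\cite{Hik,Dim,AK}. It is an integral of a product of Faddeev's quantum dilogarithms, analytic in a parameter $\tau$ in the cut plane $\C'=\C\setminus(-\infty,0]$, and its saddle points are the solutions of Thurston's gluing equations.

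Celoria, Hodgson and Rubinstein~\cite{CHR} recently proved the Dehn filling formula of Gang and Yonekura~\cite{GY} for the index, and used it to study $q$-series attached to closed manifolds. For both closed and cusped manifolds the index is expected to reflect hyperbolic geometry. The conjectural explanation is that it is tied to the state integral by an exact formula. The aim of this paper is to prove such a formula.

The conjecture is due to Beem, Dimofte and Pasquetti~\cite{BDP}, following~\cite{Pas}. It was put in matrix form by Garoufalidis, Gu and Mari\~no~\cite{GGM1,GGM2} and by Garoufalidis and Zagier~\cite{GZ}. Write $q=e^{2\pi i\tau}$ and $\tq=e^{-2\pi i/\tau}$. Up to elementary factors, one expects a single matrix $H(x;q)$ of \emph{holomorphic blocks} such that
\[
\text{state integral}=H(x;q)H(\tilde x;\tq^{-1})^T,\qquad
\text{index}=H(x;q)H(x^{-1};q^{-1})^T,
\]
and such that $H(x;q)H(x;q^{-1})^T$ is rational. Eliminating $H$ leaves a statement about the two invariants alone: the index should be bilinear in the state integrals at $\tau$ and $-\tau$, with coefficients rational in $\tilde x$ and $\tq$.

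To our knowledge, results of this kind have been obtained by summing residues~\cite{GK}, for manifolds whose state integral reduces to a one-dimensional integral. These include the simplest hyperbolic knots~\cite{GGM2,GZ} and a closed manifold studied by Wheeler~\cite{Whe}. The general factorisation is described as conjectural in~\cite{GW2,DGGu}. We prove the following (see Theorems~\ref{thm:main}, \ref{thm:cusped} and~\ref{thm:closed} for the precise statements).

\begin{theorem*}
Let $\tri$ be an ideal triangulation with $n$ tetrahedra, with a slope chosen on each cusp. There are finitely many explicit Laurent polynomials $B_{\gamma\gamma'}\in\Z[\tq^{\pm\frac12}]$ such that, for $\Im\tau>0$,
\[
\ind(q)=i^{-n}\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,Z^\gamma(\tau)\,Z^{\gamma'}(-\tau),
\]
where the $Z^\gamma$ are the state integrals of $\tri$ with monomial insertions. The formula holds, up to an explicit monomial, for the generating series of the $3$D index in all boundary classes if $\tri$ has a strict angle structure. It holds, with a factor $\frac12$, for the Gang-Yonekura index and the filled state integral of a closed Dehn filling, if the Gang-Yonekura sum converges absolutely.
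\end{theorem*}

Triangulations with strict angle structures exist for all hyperbolic link complements in $S^3$ by~\cite{HRS}, and for all cusped hyperbolic $3$-manifolds by a recent result of Ge~\cite{Ge}.

Our proof does not use blocks. The contours of $Z(\tau)$ and $Z(-\tau)$ are perpendicular, so in each tetrahedron their product is a copy of the complex plane. We place a periodic Cauchy kernel on this plane. Its poles are indexed by the integers, and the residues are the generating series of the tetrahedral index (Proposition~\ref{prop:one_tet}). A determinant assembles these local identities and cancels all mixed terms.

The same determinant introduces monomials which, in general, make the integrals diverge. Their effect is negligible when $|\tau|$ is large, so we prove the formula there and continue analytically. For this we show that the state integral is meromorphic in all its parameters, and that its poles come from embedded normal surfaces (Proposition~\ref{prop:continuation}). The normal surface conditions used to make the index converge then keep us away from these poles.

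As an application, Theorem~\ref{thm:modular} shows that the matrix of descendant indices is invertible and transforms under $\tau\mapsto-1/\tau$ by matrices that extend to $\C'$. This is quantum modularity of the type studied in~\cite{GZ,GW1}.

Several ingredients have classical models. Our determinant is a version of the Bezoutian of a complete intersection~\cite{SS}. The formula is analogous to the twisted period relations of Cho and Matsumoto~\cite{CM} and to Tarasov's bilinear identity for $q$-hypergeometric integrals~\cite{Tar}. The continuation argument follows Bernstein's method~\cite{Ber}. A different quadratic expression in state integrals, related to the Kashaev-Luo-Vartanov invariant, is studied by Wong~\cite{Won}.

All our identities concern a fixed triangulation. We do not prove that the closed index is independent of the surgery description, which is the first open question of~\cite{CHR}. Nor do we construct normalised blocks.

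\section{The 3D index}\label{sec:index}

Throughout, $\ee(x)=e^{2\pi i x}$, $q^{a}=\ee(a\tau)$, $\tq^{\,a}=\ee(-a/\tau)$ and $\one=(1,\dots,1)$. The letters $C$ and $\varepsilon$ denote positive constants whose values may change. In this section $\Im\tau>0$.

\subsection{Quad coordinates}
We follow the conventions of~\cite[Sec.~2 and~5]{CHR}. A vector of quad coordinates for $n$ tetrahedra is written $S=(S_j,S_j',S_j'')_{j=1}^n\in\Z^{3n}$, and the unit vectors are $v_j,v_j',v_j''$. Put $\varrho(S)=\sum_jS_j$. Let $\T$ be the span of the tetrahedral solutions $v_j+v_j'+v_j''$. We identify $\Lambda=\Z^{3n}/\T$ with $\Z^n\times\Z^n$ through
\[
m_j=S_j'-S_j'',\qquad e_j=S_j-S_j'.
\]
The Neumann-Zagier form is then $\omega((m,e),(m',e'))=e\cdot m'-m\cdot e'$, so that
\[
\omega(v_j,v_j')=\omega(v_j',v_j'')=\omega(v_j'',v_j)=1.
\]

Each class in $\Lambda_\R$ has a \emph{minimal} representative, whose smallest coordinate in each tetrahedron is $0$. For this representative put $\delta(S)=\sum_j(S_jS_j'+S_j'S_j''+S_j''S_j)$. The class is \emph{embedded} if $\delta(S)=0$. We always represent an embedded class by its minimal representative.

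\subsection{The tetrahedral index}
The tetrahedral index is
\begin{equation}\label{eq:tet}
\itet(m,e)=\sum_{l\ge\max(0,-e)}\frac{(-1)^lq^{\frac{l(l+1)}2-(l+\frac e2)m}}{(q;q)_l(q;q)_{l+e}}.
\end{equation}
We use the following standard facts (see~\cite{DGG13} and~\cite[Sec.~5.1]{CHR}): $\itet(m,e)=\itet(-e,-m)$,
\begin{gather}
\sum_{e\in\Z}\itet(m,e)z^e=\frac{(q^{1-\frac m2}z^{-1};q)_\infty}{(q^{-\frac m2}z;q)_\infty}\qquad(0<|z|<1),\label{eq:gen}\\
q^{\frac e2}\itet(m+1,e)+q^{-\frac m2}\itet(m,e+1)=\itet(m,e),\label{eq:3term}
\end{gather}
and $\jtet(S)=\prod_j(-q^{\frac12})^{-S_j'}\itet(m_j,e_j)$ is symmetric in the three coordinates of each tetrahedron. The function
\[
\psi(S)=(-q^{\frac12})^{\varrho(S)}\jtet(S)=\prod_j(-q^{\frac12})^{e_j}\itet(m_j,e_j)
\]
is defined on $\Lambda$. Since $\jtet(k,0,d)=\itet(-k,d)$, equation~\eqref{eq:tet} gives
\begin{equation}\label{eq:bound}
|\jtet(S)|\le C|q|^{\delta(S)/2}\qquad\text{for minimal }S,
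\end{equation}
locally uniformly in $\tau$. In particular $\psi$ is bounded.

\subsection{Index sums}
Until Section~\ref{sec:manifolds}, the only input is a symmetric rational $n\times n$ matrix $A$. Put
\[
\Gamma=\{m\in\Z^n: Am\in\Z^n\},\qquad L=\{(m,Am):m\in\Gamma\}\subset\Lambda .
\]
The lattice dual to $\Gamma$ is $\Gamma^*=\Z^n+A\Z^n$. The \emph{flux} $c(m,e)=e-Am$ maps $\Lambda$ onto $\Gamma^*$ with kernel $L$, and
\[
\omega(\gamma,\gamma')=c(\gamma)\cdot m(\gamma')-m(\gamma)\cdot c(\gamma').
\]

\begin{defn}
For $t\in\C^n$, the \emph{weight} of $S\in\Z^{3n}$ is $w_t(S)=(-q^{\frac12})^{\varrho(S)}\ee(-t\cdot m(S))$. We call $t$ \emph{efficient} if $|w_t(F)|<1$ for every non-zero embedded $F\in L$.
\end{defn}

The embedded classes in $L_\R$ form finitely many rational cones. So efficiency amounts to finitely many of the linear inequalities
\begin{equation}\label{eq:eff}
\Im(t\cdot m(F))<\tfrac12\varrho(F)\Im\tau,
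\end{equation}
and the efficient pairs $(t,\tau)$ form a convex open set.

Let $t^+,t^-\in\C^n$ satisfy $t^++t^-=\tau c$ with $c\in\Gamma^*$, and put $t^\circ=\frac12(t^+-t^-)$. Define
\begin{equation}\label{eq:index}
\ind(t^+,t^-;\tau)=\sum_{\substack{S\in\Lambda\\c(S)=c}}\ee(-t^\circ\cdot m(S))\,\psi(S)=\sum_{\substack{S\in\Lambda\\c(S)=c}}w_{t^\circ}(S)\jtet(S).
\end{equation}

\begin{lem}\label{lem:conv}
For fixed $c$, the sum~\eqref{eq:index} converges absolutely and locally uniformly on the set of efficient $(t^\circ,\tau)$.
\end{lem}
\begin{proof}
Evaluated on minimal representatives, $\log|w_{t^\circ}|$ is a continuous piecewise linear function on $\Lambda_\R$. It is negative in the embedded directions of $L_\R$, and $\delta$ is positive in the other directions. By compactness, each $S$ in some conic neighbourhood of $L_\R$ satisfies $\log|w_{t^\circ}(S)|\le-\varepsilon|S|$ or $\delta(S)\ge\varepsilon|S|^2$. This neighbourhood contains all but finitely many points of a coset of $L$. Now apply~\eqref{eq:bound}.
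\end{proof}

\section{The tetrahedral equations}\label{sec:equations}

Let $W$ be the algebra over $\Z[q^{\pm\frac12}]$ with basis $X^\gamma$, $\gamma\in\Lambda$, and product $X^\gamma X^{\gamma'}=q^{\omega(\gamma,\gamma')/2}X^{\gamma+\gamma'}$. For $S\in\Z^{3n}$ put $\hX^S=(-q^{\frac12})^{\varrho(S)}X^S$. Let $\mathfrak a$ be the left ideal generated by
\begin{equation}\label{eq:teteq}
1-\hX^{v_j}-\hX^{-v_j'},\qquad 1-\hX^{v_j'}-\hX^{-v_j''},\qquad 1-\hX^{v_j''}-\hX^{-v_j}\qquad(1\le j\le n).
\end{equation}
For each $j$, these three elements are left multiples of one another by units. A vector in a $W$-module \emph{satisfies the tetrahedral equations} if $\mathfrak a$ annihilates it. For example, $W$ acts on functions on $\Lambda$ by
\[
(X^\gamma f)(S)=q^{\omega(\gamma,S)/2}f(S-\gamma),
\]
and~\eqref{eq:3term} says that $\psi$ satisfies the tetrahedral equations.

The next lemma will be used to improve rates of decay along $L_\R$.

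\begin{lem}\label{lem:depth}
There are $\varepsilon>0$ and a finite set $\mathcal F$ of non-zero embedded classes in $L$ with the following property. For $M\ge1$ put
\[
p_M=\prod_{F\in\mathcal F}\prod_{d=0}^{M-1}(1-q^d\hX^F).
\]
Then for every non-zero $\xi\in L_\R$ there is a congruence $p_M\equiv\sum_\gamma a_\gamma X^\gamma \bmod\mathfrak a$ in which each $\gamma$ satisfies $\omega(\gamma,\xi)\ge\varepsilon M|\xi|$. For fixed $M$, finitely many congruences suffice for all $\xi$.
\end{lem}
\begin{proof}
Multiplying on the left by $X^\ell$ with $\ell\in L$ does not change the numbers $\omega(\gamma,\xi)$. By compactness it is therefore enough to treat a neighbourhood of one direction $\xi$, using at most one class $F$. Let $S$ be the minimal representative of $\xi$. The list~\eqref{eq:teteq} is cyclically symmetric, so we may rename the quads of any tetrahedron cyclically.

Suppose that $\xi$ is not embedded, say $S_j,S_j'>0=S_j''$. Then $\omega(v_j,\xi)=S_j'$ and $\omega(-v_j',\xi)=S_j$ are positive, and we use $1\equiv(\hX^{v_j}+\hX^{-v_j'})^M$.

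Suppose that $\xi$ is embedded, say with support $\{v_j:j\in J\}$. Choose an integral embedded $F\in L$ with the same support. Let $V_d$ be the span of the $X^\gamma$ with $\gamma=-\sum_{j\in J}k_jv_j'$, all $k_j\ge0$, and $\omega(\gamma,F)=\sum k_jF_j\ge d$. Repeated use of $\hX^{v_j}\equiv1-\hX^{-v_j'}$ gives $\hX^F\in1+V_1+\mathfrak a$. Since $\hX^FX^\gamma=q^{-\omega(\gamma,F)}X^\gamma\hX^F$, we get $(1-q^d\hX^F)V_d\subset V_{d+1}+\mathfrak a$. Hence $\prod_{d<M}(1-q^d\hX^F)\in V_M+\mathfrak a$. Finally, $\omega(-v_j',\cdot)$ is positive near $\xi$ for each $j\in J$.
\end{proof}

\section{State integrals}\label{sec:state}

\subsection{Faddeev's function}
Let $\tau\in\C'$ and $\bb=\sqrt\tau$ with $\Re\bb>0$. We use two coordinates, $z$ and $u=-i\bb z$, and write $\Phi_\tau(u)$ for Faddeev's quantum dilogarithm $\Phi_\bb(z)$. We recall its properties from~\cite{Fad} and the appendix of~\cite{AK}.

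It is holomorphic in $z$ and $\bb$ for $\Im z<\frac12\Re(\bb+\bb^{-1})$, and $\Phi_\bb=\Phi_{1/\bb}$. In each closed horizontal strip in this half-plane it is $O(1)$ for $\Re z\le0$ and $O(|e^{\pi iz^2}|)$ for $\Re z\ge0$, locally uniformly in $\bb$. It satisfies
\begin{equation}\label{eq:shift}
\Phi_\tau(u-\tfrac\tau2)=(1+\ee(u))\Phi_\tau(u+\tfrac\tau2),\qquad
\Phi_\tau(u-\tfrac12)=(1+\ee(\tfrac u\tau))\Phi_\tau(u+\tfrac12).
\end{equation}
For $\Im\tau>0$,
\begin{equation}\label{eq:product}
\Phi_\tau(u)=\frac{(-q^{\frac12}\ee(u);q)_\infty}{(-\tq^{\frac12}\ee(u/\tau);\tq)_\infty},\qquad
\Phi_{-\tau}(u)=\frac{(-\tq^{\frac12}\ee(-u/\tau);\tq)_\infty}{(-q^{\frac12}\ee(u);q)_\infty}.
\end{equation}

\subsection{The integral and its descendants}
For $u,t\in\C^n$ put
\[
\Phi(u)=\prod_j\Phi_\tau(u_j),\qquad G_t(u)=\ee\Big(\frac{t\cdot u-\frac12u^TAu}{\tau}\Big)=e^{\pi iz^TAz+2\pi t\cdot z/\bb}.
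\]

\begin{defn}
The \emph{state integral} of $A$ is
\[
Z(t;\tau)=|\Z^n/\Gamma|^{-\frac12}\int_{(\R+i\eta)^n}\Phi\,G_t\,dz,\qquad 0<\eta<\tfrac12\Re(\bb+\bb^{-1}).
\]
\end{defn}

Up to conventions and an elementary factor, this is the Neumann-Zagier form of the state integral given in~\cite{Dim,DG}. It converges absolutely if $\Re(t/\bb)-\eta A\one\in(0,\eta)^n$, for instance if $\Re(t/\bb)$ is near $\eta\mathbf a$, where
\[
\mathbf a=A\one+\tfrac12\one .
\]
By Cauchy's theorem it is independent of $\eta$ subject to these conditions. It satisfies
\begin{equation}\label{eq:sym}
Z(t;\tau)=Z(t/\tau;1/\tau).
\end{equation}

For $\gamma=(m,e)$ with flux $c$, define operators on functions of $u$ and on functions of $t$ by
\begin{align*}
X^\gamma f(u)&=\ee\big(-e\cdot(u+\tfrac{\tau m}2)\big)f(u+\tau m),& X^\gamma f(t)&=\ee\big(-m\cdot(t-\tfrac{\tau c}2)\big)f(t-\tau c),\\
\tX^\gamma f(u)&=\ee\big(-e\cdot(u+\tfrac m2)/\tau\big)f(u+m),& \tX^\gamma f(t)&=\ee\big(-m\cdot(t-\tfrac c2)/\tau\big)f(t-c).
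\end{align*}
In each variable the $X^\gamma$ give an action of $W$, and the $\tX^\gamma$ give a commuting action with $q$ replaced by $\tq^{-1}$. The symmetry~\eqref{eq:sym} exchanges the two actions. Applying the transpose of one of these operators to $G_t(u)$ in the variable $u$ is the same as applying the operator in the variable $t$. If $F\in L$, then $\hX^F$ acts on functions of $t$ as multiplication by $w_t(F)$. By~\eqref{eq:shift}, $\Phi$ satisfies the tetrahedral equations for both actions.

We call $Z^\gamma=\tX^\gamma Z$ a \emph{descendant} of $Z$. For large $|\tau|$, descendants are given by convergent integrals.

\begin{lem}\label{lem:large}
Fix a finite set of $\gamma\in\Lambda$, and let $\bb$ lie in a closed subsector of $\Re\bb>0$. There is $\varepsilon>0$ such that the following holds for all large $|\bb|$ and $|\Re(t/\bb)-\mathbf a|<\varepsilon$. The functions $(\tX^\gamma\Phi)G_t$ are holomorphic and $O(e^{-\sum|z_j|})$ on $|\Im z-\one|\le\varepsilon$, and
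\[
Z^\gamma(t;\tau)=|\Z^n/\Gamma|^{-\frac12}\int_{(\R+i)^n}(\tX^\gamma\Phi)\,G_t\,dz .
\]
\end{lem}
\begin{proof}
If $\gamma=0$, $\Im z=\one$ and $\Re(t/\bb)=\mathbf a$, the integrand is $O(e^{-\pi\sum|z_j|})$. In the coordinate $z$, the operator $\tX^\gamma$ shifts by $im/\bb$ and multiplies by a constant times $e^{-2\pi e\cdot z/\bb}$. So all exponential rates change by $O(\varepsilon+|\bb|^{-1})$, and no pole enters the strip. The formula follows by moving the contour by $im/\bb$.
\end{proof}

\subsection{Meromorphic continuation}

\begin{prop}\label{prop:continuation}
The state integral extends to a meromorphic function on $\C^n\times\C'$ which satisfies the tetrahedral equations for $X$ and $\tX$. Every $Z^\gamma$ is holomorphic outside the hypersurfaces
\[
w_t(F)=q^{-d},\qquad F\in\mathcal F,\ d\in\Z_{\ge0}.
\]
In particular, if $\Im\tau>0$ and $t$ is efficient, every $Z^\gamma$ is holomorphic at $(t,\tau)$ and at $(-t,-\tau)$.
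\end{prop}
\begin{proof}
Let $h$ be an entire function with Gaussian decay in horizontal strips. For $x\in W$ put $\langle x\Phi,h\rangle=\int_{\R^n}\Phi\cdot({}^txh)\,dz$, where ${}^tx$ is the transpose of $x$. This vanishes for $x\in\mathfrak a$. Indeed, in one variable, the middle element of~\eqref{eq:teteq} gives
\[
\int\Phi(u)\big(h(u)-(1+q^{-\frac12}\ee(u))h(u-\tau)\big)dz=\int\big(\Phi(u)h(u)-\Phi(u-\tau)h(u-\tau)\big)dz,
\]
which is zero since $\Phi$ has no poles in $\Im z\le0$.

Let $\bb$ vary in a compact set and fix a small $\eta$. Put $t_\eta=\bb\eta\mathbf a$ and $t=t_\eta+i\bb y$ with $y\in\R^n$. For $\xi\in\R^n$ let $h_\xi(z)=G_{t_\eta}e^{-\pi(z-\xi)^2}$. The operator $p_M$ acts on functions of $t$ as multiplication by a function $p_M(t)$. Fubini's theorem gives
\begin{equation}\label{eq:window}
\int_{\R^n}p_M(t)Z(t;\tau)\,e^{-\pi y^2-2\pi iy\cdot\xi}\,dy=|\Z^n/\Gamma|^{-\frac12}\langle p_M\Phi,h_\xi\rangle .
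\end{equation}
For $\gamma=(m,e)$, the function ${}^tX^\gamma h_\xi$ is a constant independent of $\xi$ times
\[
G_{t_\eta}\,e^{-2\pi\bb\,c(\gamma)\cdot z}e^{-\pi(z-\xi-i\bb m)^2}.
\]
Since $\Phi$ is bounded on $\R^n$, it follows that
\[
|\langle X^\gamma\Phi,h_\xi\rangle|\le C_\gamma\exp\big(C|\xi|-2\pi\Re\bb\;c(\gamma)\cdot\xi\big),
\]
with $C$ independent of $\gamma$. Now $c(\gamma)\cdot\xi=\omega(\gamma,(\xi,A\xi))$. By Lemma~\ref{lem:depth}, the right-hand side of~\eqref{eq:window} is $O(e^{(C-\varepsilon M)|\xi|})$, uniformly in $\bb$. Fourier inversion extends $p_M(t)Z(t;\tau)$ holomorphically in $(y,\bb)$ to $2\pi|\Im y|<\varepsilon M-C$. Letting $M\to\infty$ gives the continuation and the location of the poles of $Z$. The same hypersurfaces serve for $Z^\gamma$, because $w_t(F)$ is invariant under translating $t$ by $\Gamma^*$.

The equations for $\tX$ hold on an open set by Lemma~\ref{lem:large}, hence everywhere. Those for $X$ follow from~\eqref{eq:sym}. For the last assertion, note that $|w_t(F)|<1\le|q^{-d}|$, and that replacing $(t,\tau)$ by $(-t,-\tau)$ inverts both $w_t(F)$ and $q$.
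\end{proof}

\section{The bilinear formula}\label{sec:formula}

Let $\Im\tau>0$. We take two sets of variables, labelled $+$ and $-$, belonging to the parameters $\tau$ and $-\tau$. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Z^n$, and put
\[
D_j=\tX_+^{(\epsilon_j,0)}\tX_-^{(-\epsilon_j,0)},\qquad Y_j=\tX_+^{(0,-\epsilon_j)}\tX_-^{(0,\epsilon_j)},\qquad K_j=\tq^{-\frac12}\tX_+^{(\epsilon_j,0)}\tX_-^{(0,-\epsilon_j)}.
\]
On functions of $(u^+,u^-)$, the operator $D_j$ shifts $(u_j^+,u_j^-)$ by $(1,-1)$, and $Y_j$ is multiplication by $\ee((u_j^++u_j^-)/\tau)$. So the $D_j$ and $Y_j$ all commute.

Choose a positively oriented basis $m^1,\dots,m^n$ of $\Gamma$. Choose Laurent polynomials $f_{ij}(D)$ and $g_{ij}(Y)$ with integer coefficients such that
\begin{equation}\label{eq:fox}
D^{m^i}-1=\sum_jf_{ij}(D)(D_j-1),\qquad Y^{Am^i}-1=\sum_jg_{ij}(Y)(Y_j-1).
\end{equation}
These can be written down by telescoping.

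\begin{defn}
The \emph{Bezoutian} of $A$ is
\[
\mathcal B=\det\big(f_{ij}(D)K_j+g_{ij}(Y)\big)=\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,\tX_+^\gamma\tX_-^{\gamma'},
\]
where the factors $K_j$ are written on the right in each term of the determinant.
\end{defn}

The sum is finite and $B_{\gamma\gamma'}\in\Z[\tq^{\pm\frac12}]$. We can now state the main result.

\begin{thm}[Main theorem]\label{thm:main}
Let $A$ be a symmetric rational $n\times n$ matrix, let $\Im\tau>0$, and let $t^++t^-\in\tau\Gamma^*$. If $t^+$ and $-t^-$ are efficient, then
\begin{equation}\label{eq:main}
\ind(t^+,t^-;\tau)=i^{-n}\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,Z^\gamma(t^+;\tau)\,Z^{\gamma'}(t^-;-\tau),
\end{equation}
and every term is finite. More generally, for each fixed flux, \eqref{eq:main} is an identity of meromorphic functions on the set of efficient $(t^\circ,\tau)$.
\end{thm}

In particular, $\ind$ extends meromorphically to all $t^\circ\in\C^n$.

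\section{Proof of the main result}\label{sec:proof}

We first choose an open set of parameters on which all the integrals converge. We then treat one tetrahedron, and finally expand the determinant.

\subsection{The range of parameters}\label{ssec:range}
Fix the flux $c$. Let $\frac\pi8<\arg\bb<\frac{3\pi}8$, with $|\bb|$ large. The square roots of $\pm\tau$ are $\bb^+=\bb$ and $\bb^-=-i\bb$, so that
\[
u^+=-i\bb z^+,\qquad u^-=-\bb z^- .
\]
We take $t^\circ$ in a small neighbourhood of $(1+i)\bb\,\mathbf a-\frac12|\bb|^2c$. At this point $\Re(t^\pm/\bb^\pm)=\mathbf a$, so Lemma~\ref{lem:large} applies to both state integrals. The point is also efficient. Indeed, for $F\in L$,
\[
\Im(t^\circ\cdot m(F))=(\Re\bb+\Im\bb)\sum_j\big(F_j-\tfrac12F_j'-\tfrac12F_j''\big),
\]
which gives~\eqref{eq:eff} as soon as
\begin{equation}\label{eq:height}
\Re\bb+\Im\bb<\tfrac12\Im\tau .
\end{equation}

The computation below involves a finite list of shifts and monomials, which does not depend on $\bb$. As in Lemma~\ref{lem:large}, for large $|\bb|$ every product of dilogarithms, Gaussians and monomials that occurs is holomorphic and $O(e^{-\sum(|z_j^+|+|z_j^-|)})$ on a strip containing all the contours. This justifies each use of Fubini's theorem, each shift of contour and each integration by parts.

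\subsection{One tetrahedron}
Consider one pair of variables $(u^+,u^-)$, and put $\phi=\Phi_\tau(u^+)\Phi_{-\tau}(u^-)$. Let $x^\pm=\ee((\frac12\pm u^\pm)/\tau)$ and $\phi_1=\Phi_\tau(u^++1)\Phi_{-\tau}(u^-)$. By~\eqref{eq:shift} we have $\phi=(1+x^+)\phi_1$ and $D\phi=(1+x^-)\phi_1$. Also $K\phi=x^-\phi_1$ and $Y=x^+/x^-$. Hence
\begin{equation}\label{eq:CD}
D\phi-\phi=(1-Y)K\phi .
\end{equation}

The locus $Y=1$ consists of the complex lines $u^\pm=\pm s-\frac12m\tau$, with $m\in\Z$ fixed and $s\in\C$. On these lines the $\tq$-products in~\eqref{eq:product} cancel. By~\eqref{eq:gen},
\begin{equation}\label{eq:restrict}
\phi=\frac{(-q^{\frac{1-m}2}\ee(s);q)_\infty}{(-q^{\frac{1-m}2}\ee(-s);q)_\infty}=\sum_{e\in\Z}\psi(m,e)\,\ee(-es)\qquad(\Im s<\tfrac12\Im\tau).
\end{equation}

The contour $z^\pm\in\R+i$ is identified with $\C$ by $\zeta=z^-+iz^+$. The measure $dz^+dz^-$ becomes Lebesgue measure, and $Y=\ee(-\zeta/\bb)$. So the contour meets the $m$-th line once, at the point $(u_m^+,u_m^-)$ where $\zeta=m\bb$. At this point $s$ equals
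\[
s_m=(1+i)\bb+\tfrac12m|\bb|^2 .
\]
By~\eqref{eq:height}, the expansion~\eqref{eq:restrict} is valid on $s_m+\R$.

Define functionals on entire test functions $h(u^+,u^-)$ by
\begin{gather*}
\mathsf P(h)=\iint\phi\,h\,dz^+dz^-,\qquad K\mathsf P(h)=\iint(K\phi)\,h\,dz^+dz^-,\qquad \mathsf C(h)=\iint\frac{\phi\,h}{1-Y}\,dz^+dz^-,\\
\mathsf R(h)=\sum_{m\in\Z}\int_0^1(\phi\cdot D^{-1}h)(u_m^++\theta,u_m^--\theta)\,d\theta .
\end{gather*}
We only use test functions for which the decay described in Section~\ref{ssec:range} holds. The kernel $(1-Y)^{-1}$ is periodic, locally integrable, and bounded away from its poles, so $\mathsf C(h)$ converges absolutely. We let $D$ and $Y$ act on a functional $\mathsf F$ by $(D\mathsf F)(h)=\mathsf F(D^{-1}h)$ and $(Y\mathsf F)(h)=\mathsf F(Yh)$. On $\mathsf P$ and $K\mathsf P$ this agrees with the action on their densities, by a shift of contour.

\begin{prop}\label{prop:one_tet}
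We have
\[
\mathsf P=(1-Y)\mathsf C,\qquad K\mathsf P=(D-1)\mathsf C+i\,\mathsf R,\qquad (1-Y)\mathsf R=0 .
\]
\end{prop}
\begin{proof}
The first and last identities are clear. For the second, put
\[
F_\theta(\zeta)=(\phi\cdot D^{-1}h)(u^++\theta,u^--\theta).
\]
This translation moves $z^+$ by $i\theta/\bb$ and $z^-$ by $\theta/\bb$. Since $\phi$ and $h$ are holomorphic,
\[
\frac{\partial F_\theta}{\partial\theta}=\frac2\bb\,\frac{\partial F_\theta}{\partial\bar\zeta}.
\]
The kernel $(1-Y)^{-1}$ is meromorphic in $\zeta$, with simple poles of residue $\bb/2\pi i$ at the points $m\bb$. The distribution $\partial_{\bar\zeta}(1/\zeta)$ is $\pi$ times the Dirac mass at $0$. Integrating by parts gives
\[
\frac d{d\theta}\iint\frac{F_\theta}{1-Y}\,dz^+dz^-=-\frac2\bb\cdot\pi\cdot\frac{\bb}{2\pi i}\sum_mF_\theta(m\bb)=i\sum_mF_\theta(m\bb).
\]
Integrating over $0\le\theta\le1$, we obtain
\[
\iint\frac{(D\phi)\,h}{1-Y}\,dz^+dz^--(D\mathsf C)(h)=i\,\mathsf R(h).
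\]
By~\eqref{eq:CD} the first term is $\mathsf C(h)+K\mathsf P(h)$.
\end{proof}

\subsection{Expanding the determinant}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Work first in the range of Section~\ref{ssec:range}. Let $G$ be the product of the Gaussians of the two state integrals:
\[
G=\ee\Big(\frac{t^+\cdot u^+-t^-\cdot u^-}{\tau}-\frac{(u^++u^-)^TA(u^+-u^-)}{2\tau}\Big).
\]
For $m\in\Gamma$ we have $c\cdot m\in\Z$, and so $D^{-m}G=Y^{Am}G$. Therefore
\begin{equation}\label{eq:kill}
\big((D^m-Y^{Am})\mathsf F\big)(G)=0\qquad\text{for every functional $\mathsf F$ and every $m\in\Gamma$.}
\end{equation}

By Lemma~\ref{lem:large},
\begin{equation}\label{eq:lhs}
(\mathcal B\,\mathsf P^{\otimes n})(G)=|\Z^n/\Gamma|\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,Z^\gamma(t^+;\tau)Z^{\gamma'}(t^-;-\tau).
\end{equation}
Put $E_{ij}=f_{ij}(D_j-1)+g_{ij}(1-Y_j)$. By~\eqref{eq:fox}, the $i$-th row of $E$ has sum $D^{m^i}-Y^{Am^i}$. Apply Proposition~\ref{prop:one_tet} in each tetrahedron and expand by columns. This gives
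\[
\mathcal B\,\mathsf P^{\otimes n}=\sum_{J\subset\{1,\dots,n\}}i^{|J|}\,\Delta_J\,\mathsf F_J .
\]
Here $\mathsf F_J$ is the tensor product with factor $\mathsf R$ for $j\in J$ and $\mathsf C$ for $j\notin J$. The operator $\Delta_J$ is the determinant whose $j$-th column is $f_{\bullet j}$ for $j\in J$ and $E_{\bullet j}$ for $j\notin J$.

Consider the map $x\mapsto(x\mathsf F_J)(G)$ on the commutative ring $\Z[D^{\pm1},Y^{\pm1}]$. By~\eqref{eq:kill} and the identity $(1-Y)\mathsf R=0$, it vanishes on the ideal generated by the row sums of $E$ and by the $1-Y_j$ with $j\in J$. Modulo this ideal,
\[
\sum_{j\notin J}E_{\bullet j}+\sum_{j\in J}(D_j-1)f_{\bullet j}=0 .
\]
If $J$ is a proper subset, one column of $\Delta_J$ is therefore a combination of the others. Only the full subset contributes, and
\[
(\mathcal B\,\mathsf P^{\otimes n})(G)=i^n\big(\det f(D)\,\mathsf R^{\otimes n}\big)(G).
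\]

It remains to evaluate this term. On $u^\pm=\pm s-\frac12m\tau$ with $m\in\Z^n$, we have $G=\ee((Am+c)\cdot s-t^\circ\cdot m)$. So $D^k$ multiplies the $m$-th summand of $\mathsf R^{\otimes n}(G)$ by $\chi_m(k)=\ee(-(Am+c)\cdot k)$. The character $\chi_m$ of $\Z^n$ is trivial on $\Gamma$.

If $\chi_m\ne1$, then by~\eqref{eq:fox} the matrix $f(\chi_m)$ annihilates the non-zero vector $(\chi_m(\epsilon_j)-1)_j$, so its determinant vanishes. If $\chi_m=1$, that is if $Am+c\in\Z^n$, then $\det f(1)=\det(m^1,\dots,m^n)=|\Z^n/\Gamma|$. In this case~\eqref{eq:restrict} shows that the integral over the unit cube equals $\ee(-t^\circ\cdot m)\psi(m,Am+c)$. Hence
\[
(\mathcal B\,\mathsf P^{\otimes n})(G)=i^n\,|\Z^n/\Gamma|\;\ind(t^+,t^-;\tau).
\]

Comparing with~\eqref{eq:lhs} proves~\eqref{eq:main} on a non-empty open set of efficient $(t^\circ,\tau)$. The efficient set is connected, so Lemma~\ref{lem:conv} and Proposition~\ref{prop:continuation} extend the identity to all of it. If $t^+$ and $-t^-$ are efficient, then so is their midpoint $t^\circ$, and each term is finite by Proposition~\ref{prop:continuation}.
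\end{proof}

\section{Cusped and closed manifolds}\label{sec:manifolds}

\subsection{Cusped manifolds}
Let $\tri$ be an oriented ideal triangulation with $n$ tetrahedra and $r$ torus cusps. Let $\mathcal Q\subset\Z^{3n}$ be its lattice of $Q$-normal classes, with formal Euler characteristic $\chi$ and boundary map $\partial$. The $3$D index with boundary class $b$ is~\cite{GHHR,CHR}
\[
\ind^b_\tri(q)=\sum_{S\in\mathcal Q/\T,\ \partial S=b}(-q^{\frac12})^{-\chi(S)}\jtet(S).
\]
Choose a homology basis $\alpha_i,\beta_i$ on each cusp, and write $\partial S=\sum_i(k_i(S)\alpha_i+h_i(S)\beta_i)$. For $h\in\Z^r$ and $\mu\in\C^r$ we form the generating series, or \emph{rotated index},
\[
\ind_\tri(h,\mu)=\sum_{k\in\Z^r}\ee(k\cdot\mu)\,\ind_\tri^{\sum(k_i\alpha_i+h_i\beta_i)}(q).
\]

Let $L\subset\mathcal Q/\T$ be the kernel of $h$. By the Neumann-Zagier relations~\cite{NZ}, it is the set of integer points of a Lagrangian subspace of $\Lambda_\R$. Every Lagrangian subspace is transverse to some coordinate Lagrangian (see also~\cite[App.~A]{DG}). So after renaming the quads of each tetrahedron cyclically, $L_\R$ is the graph $e=Am$ of a symmetric rational matrix $A$. The state integral and the Bezoutian of $\tri$ are those of $A$.

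Define $\nu,\kappa_i\in\Q^n$ by $\nu\cdot m(S)=\chi(S)+\varrho(S)$ and $\kappa_i\cdot m(S)=k_i(S)$ for $S\in L$. Put
\[
t(\mu)=\tfrac{1+\tau}2\,\nu-\sum_i\mu_i\kappa_i .
\]
The character $w(S)=(-q^{\frac12})^{-\chi(S)}\ee(k(S)\cdot\mu)$ of $\mathcal Q$ then agrees with $w_{t(\mu)}$ on the classes in $L$. If no $Q$-normal class has $h(S)=h$, the rotated index is zero. Otherwise choose such a class $S_0$, and put $c=c(S_0)$ and $\lambda=w(S_0)/w_{t(\mu)}(S_0)$. Summing over $S_0+L$ gives
\begin{equation}\label{eq:rot}
\ind_\tri(h,\mu)=\lambda\,\ind\big(t(\mu)+\tfrac{\tau c}2,\,-t(\mu)+\tfrac{\tau c}2;\tau\big).
\end{equation}

\begin{thm}\label{thm:cusped}
Let $\tri$ admit a strict angle structure, and let $\Im\tau>0$. Then the rotated index converges for $\Im\mu$ in a non-empty open set. There, as meromorphic functions of $\mu$,
\[
\ind_\tri(h,\mu)=i^{-n}\lambda\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,Z^\gamma\big(t(\mu)+\tfrac{\tau c}2;\tau\big)\,Z^{\gamma'}\big(-t(\mu)+\tfrac{\tau c}2;-\tau\big).
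\]
In particular, every series $\ind_\tri^b(q)$ is a Fourier coefficient of a finite bilinear combination of state integrals.
\end{thm}
\begin{proof}
Let $\theta\in(0,\pi)^{3n}$ be the angle structure. The functional $\theta\cdot S+\pi\chi(S)$ vanishes on edge and tetrahedral solutions, so it depends only on $\partial S$. We can therefore choose $\Im\mu$ so that $|w(S)|=|q|^{\theta\cdot S/2\pi}$ on $L$. Then $t(\mu)$ is efficient, and this is an open condition on $\Im\mu$.

By~\eqref{eq:rot} and Theorem~\ref{thm:main}, it remains to check that the arguments of the state integrals avoid the hypersurfaces of Proposition~\ref{prop:continuation} for generic $\mu$. Let $F\in\mathcal F$. If $k(F)\ne0$, the weight of $F$ is a non-constant function of $\mu$. If $k(F)=0$, then $\partial F=0$, so $c\cdot m(F)=\omega(S_0,F)=0$. The weight of $F$ at $t(\mu)\pm\frac12\tau c$ is then $w(F)$, which has modulus less than $1$.
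\end{proof}

\subsection{Closed manifolds}
Let $\tri$ have one cusp, and let $\alpha$ be the filling curve. In the above notation, the Gang-Yonekura index~\cite{GY}, \cite[Sec.~6]{CHR} of the filling is
\begin{equation}\label{eq:GY}
\ind_{\tri(\alpha)}(q)=\tfrac12\Big(\ind_\tri\big(0,\tfrac{1-\tau}2\big)+\ind_\tri\big(0,\tfrac{1+\tau}2\big)-\ind_\tri\big(2,\tfrac12\big)-\ind_\tri\big(-2,\tfrac12\big)\Big).
\end{equation}
Call $\alpha$ \emph{efficient} if $\chi(F)+|k(F)|<0$ for all non-zero embedded $F\in L$. In other words, each embedded normal surface which is closed or spun with slope $\alpha$, other than the vertex links, caps off to a surface of negative Euler characteristic.

This is exactly the condition for~\eqref{eq:GY} to converge absolutely as a sum over normal classes. It is sufficient by Lemma~\ref{lem:conv}. It is necessary because $\jtet(lF)\to1$ as $l\to\infty$ for embedded $F$. If $\tri$ is $1$-efficient, all but finitely many slopes are efficient. Indeed, $\omega$ vanishes on each cone of compatible quads, so each such cone carries at most one boundary slope.

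Let $S_\beta$ be the peripheral solution with $\partial S_\beta=\pm2\beta$ and $\chi(S_\beta)=0$. By the Neumann-Zagier relations we may choose the sign so that $\omega(S_\beta,S)=k(S)$ on $L$, that is, $c(S_\beta)=\kappa$. Define the \emph{filled state integral} (compare~\cite{BGL}) and its descendants by
\[
Z_\alpha=(1-\hX^{S_\beta})Z,\qquad Z_\alpha^\gamma=\tX^\gamma Z_\alpha .
\]

\begin{thm}\label{thm:closed}
Let $\alpha$ be efficient, let $\Im\tau>0$, and put $t_\alpha=t(\frac{1-\tau}2)$. Then
\[
\ind_{\tri(\alpha)}(q)=\frac{i^{-n}}2\sum_{\gamma,\gamma'}B_{\gamma\gamma'}(\tq)\,Z_\alpha^\gamma(t_\alpha;\tau)\,Z_\alpha^{\gamma'}(-t_\alpha;-\tau),
\]
and every term is finite.
\end{thm}
\begin{proof}
Put $t_0=t(\frac12)$, $t_1=t_0+\frac12\tau\kappa=t_\alpha$ and $t_2=t_0-\frac12\tau\kappa$. The weight of $F\in L$ at $t_1$ or $t_2$ has modulus $|q|^{-(\chi(F)\pm k(F))/2}$, so both points are efficient. Let $\lambda=w_{t_0}(S_\beta)^{-1}$. Taking $S_0=0,\pm S_\beta$ in~\eqref{eq:rot} turns~\eqref{eq:GY} into
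\[
2\,\ind_{\tri(\alpha)}=\ind(t_1,-t_1)+\ind(t_2,-t_2)-\lambda\,\ind(t_1,-t_2)-\lambda^{-1}\ind(t_2,-t_1).
\]
Since $X$ and $\tX$ commute, we also have
\begin{align*}
Z_\alpha^\gamma(t_1;\tau)&=Z^\gamma(t_1;\tau)-\lambda^{-1}Z^\gamma(t_2;\tau),\\
Z_\alpha^\gamma(-t_1;-\tau)&=Z^\gamma(-t_1;-\tau)-\lambda Z^\gamma(-t_2;-\tau).
\end{align*}
Apply Theorem~\ref{thm:main} to each of the four terms.
\end{proof}

\section{Quantum modularity}\label{sec:modular}

We return to an arbitrary $A$, and let $t$ vary freely. For a triangulation, this means allowing holonomy around the edges as well as along the chosen slopes.

At $q^{\frac12}=1$ the tetrahedral equations define the variety $V\subset\operatorname{Hom}(\Lambda,\C^*)$ of shapes of $n$ tetrahedra. The fibres of the restriction map $V\to\operatorname{Hom}(L,\C^*)$ are the solution sets of the gluing equations with prescribed holonomies. Let $N$ be the degree of this map.

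We will need a combinatorial formula for $N$. The embedded classes in $\Lambda_\R$ form $3^n$ cones $\sigma$, each spanned by one quad $\sigma_j$ from each tetrahedron. Let $\Lambda_\sigma$ be the lattice spanned by these quads. Choose a generic $c_0\in\Gamma^*$. Then there are finitely many real embedded classes $s_\sigma$ of flux $c_0$, each interior to a cone $\sigma$ on which the flux is injective.

Under the identification given by $\omega$, the union of the cones is the tropical variety of $V$, and all its multiplicities are $1$. The flux is injective on the cone spanned by the $v_j$, so the restriction map is generically finite. The push-forward formula of Sturmfels and Tevelev~\cite[Thm.~1.1]{ST} expresses its degree as a sum of lattice indices over a generic tropical fibre:
\[
N=\sum_\sigma N_\sigma,\qquad N_\sigma=|\Gamma^*/c(\Lambda_\sigma)| .
\]

Given $\gamma_1,\dots,\gamma_N\in\Lambda$, define meromorphic matrices
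\[
\mathbf Z(t;\tau)=\big(X^{\gamma_i}\tX^{\gamma_j}Z\big)(t;\tau),\qquad
\mathbf I(t;\tau)=\big(X_+^{\gamma_i}X_-^{\gamma_j}\ind\big)(t,-t;\tau).
\]
The first is defined for $\tau\in\C'$. The second is defined for $\Im\tau>0$, and its entries are index sums, up to monomials.

\begin{thm}\label{thm:modular}
There are $\gamma_1,\dots,\gamma_N\in\Lambda$, and a matrix $\mathbf B(t;\tau)$ rational in $q^{\frac12}$ and the $\ee(t\cdot m)$, $m\in\Gamma$, with the following properties. The matrices $\mathbf I$, $\mathbf Z$ and $\mathbf B$ are invertible as meromorphic matrices, and for $\Im\tau>0$
\begin{gather}
\mathbf I(t;\tau)=\mathbf Z(t;\tau)\,\mathbf B\big(\tfrac t\tau;\tfrac1\tau\big)\,\mathbf Z(-t;-\tau)^T,\label{eq:matrix}\\
\mathbf I\big(\tfrac t\tau;-\tfrac1\tau\big)=\Big(\mathbf Z(t;\tau)\,\mathbf B\big(\tfrac t\tau;\tfrac1\tau\big)\Big)^{-1}\,\mathbf I(t;\tau)\,\Big(\mathbf B(-t;-\tau)\,\mathbf Z(-t;\tau)\Big).\label{eq:modular}
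\end{gather}
The two outer factors in~\eqref{eq:modular} are meromorphic on $\C^n\times\C'$.
\end{thm}

The proof combines Theorem~\ref{thm:main} with an upper and a lower bound on ranks.

\begin{lem}\label{lem:upper}
Over the field of fractions of $\Q[q^{\pm\frac12}][L]$, the module $W/\mathfrak a$ is spanned by $N$ monomials $X^{\gamma_1},\dots,X^{\gamma_N}$.
\end{lem}
\begin{proof}
Let $\mathcal O$ be the localisation of $\Q[q^{\pm\frac12}][L]$ at the prime $(q^{\frac12}-1)$. For any $\gamma$, the element $X^\gamma p_1$ is a unit of $\mathcal O$ times $X^\gamma$. Apply Lemma~\ref{lem:depth} to the $\xi\in L_\R$ with $m(\xi)=-c(\gamma)$. This writes $X^\gamma$, modulo $\mathfrak a$, as an $\mathcal O$-combination of monomials whose fluxes have squared length at most $|c(\gamma)|^2-\varepsilon|c(\gamma)|+C$. Monomials of equal flux differ by units, so $\mathcal O\otimes W/\mathfrak a$ is finitely generated. Its reduction at $q^{\frac12}=1$ is the function field of $V$, which has dimension $N$. Nakayama's lemma finishes the proof.
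\end{proof}

\begin{lem}\label{lem:lower}
Fix $\tau$ and $t_0$ with $\Im\tau>0$ and $w_{t_0}(F)\notin q^\Z$ for all $F\in\mathcal F$. Then the matrix
\[
I(a^+,a^-)=\ind(t_0+\tau a^+,-t_0+\tau a^-;\tau),\qquad a^\pm\in\Gamma^*,
\]
has rank at least $N$.
\end{lem}
\begin{proof}
The entries are finite by Proposition~\ref{prop:continuation} and~\eqref{eq:main}. We let an integer $R$ tend to infinity, with $a^\pm-Rc_0$ in a fixed finite set. Write $t^\pm=\pm t_0+\tau a^\pm$ and $c=a^++a^-$. Then $t^\circ$ also stays in a finite set. Let $H>0$ be arbitrary.

\smallskip\noindent\emph{Step 1: truncating the sum.}
For efficient $t^\circ$, shifting the summation variable by elements of $L$ gives
\begin{equation}\label{eq:pM}
p_M(t^+)\,\ind(t^+,t^-;\tau)=\sum_{c(S)=c}\ee(-t^\circ\cdot m(S))\,(p_M\psi)(S).
\end{equation}
The function $\psi$ is bounded and satisfies the tetrahedral equations. So Lemma~\ref{lem:depth} gives $|p_M\psi(S)|\le C_Me^{-\varepsilon M|S|}$ in a conic neighbourhood of $L_\R$. For large $M$, equation~\eqref{eq:pM} therefore continues analytically to our values of $t^\circ$. If the constant $\rho$ is large, the terms with $|S|>\rho R$ contribute $O(e^{-HR})$.

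The sum of the other terms is $p_M(t^+)$ times the corresponding part of~\eqref{eq:index}, up to terms within bounded distance of the sphere $|S|=\rho R$. For large $\rho$ we have $\delta(S)\ge\varepsilon R^2$ there, so these terms are negligible by~\eqref{eq:bound}. Our assumption on $t_0$ keeps $p_M(t^+)$ away from $0$. Hence
\[
I(a^+,a^-)=\sum_{c(S)=c,\ |S|\le\rho R}w_{t^\circ}(S)\jtet(S)+O(e^{-HR}).
\]
By~\eqref{eq:bound} again, we may restrict to those $S$ for which $S/2R$ lies in a small neighbourhood of one of the $s_\sigma$.

\smallskip\noindent\emph{Step 2: the contribution of one cone.}
Let $\sigma_j''$ be the quad cyclically preceding $\sigma_j$, and write $S=\sum_j(k_j\sigma_j+d_j\sigma_j'')$. Near $2Rs_\sigma$ each $k_j$ is at least $\varepsilon R$. By~\eqref{eq:tet},
\[
\jtet(S)=\sum_{\substack{l^\pm\in\Z^n_{\ge0}\\ l^+-l^-=d}}\lambda^+_{l^+}\lambda^-_{l^-}\,q^{\frac12k\cdot(l^++l^-)},
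\]
where the coefficients $\lambda^\pm_l$ are bounded and $\lambda_0^\pm=1$. Up to $O(e^{-HR})$, we may restrict $l^\pm$ to a finite set depending on $H$.

Let $U$ and $U''$ be the matrices with columns $c(\sigma_j)$ and $c(\sigma''_j)$. The relations $\omega(\sigma_i,\sigma_j)=\omega(\sigma_i'',\sigma_j'')=0$ and $\omega(\sigma_i'',\sigma_j)=\delta_{ij}$ give
\[
k=U^{-1}c-Pd,\qquad m(S)=Q_\sigma c-U^{-T}d,
\]
where $P=U^{-1}U''$ and $Q_\sigma$ are symmetric. Therefore
\[
-t^\circ\cdot m(S)+\frac\tau2\,k\cdot(l^++l^-)=\sum_\pm\Big(\mp\frac{(t^\pm)^TQ_\sigma t^\pm}{2\tau}+l^\pm\cdot U^{-1}t^\pm\mp\frac\tau2(l^\pm)^TPl^\pm\Big).
\]
The exponent $\varrho(S)$ is linear in $a^\pm$ and $l^\pm$. The indicator function of the condition $k\in\Z^n$ is
\[
N_\sigma^{-1}\sum_\chi\chi(a^+-U''l^+)\,\chi(a^-+U''l^-),
\]
where $\chi$ runs over the characters of $\Gamma^*/c(\Lambda_\sigma)$. So for each $\chi$ the variables labelled $+$ and $-$ separate. The vector $U^{-1}c_0$ has positive entries, so $\ee(l\cdot U^{-1}t^\pm)\to0$ for $l\ne0$. We conclude that
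\begin{equation}\label{eq:lowrank}
I(a^+,a^-)=\sum_{\sigma,\chi}F^+_{\sigma\chi}(a^+)F^-_{\sigma\chi}(a^-)+O(e^{-HR}),
\end{equation}
where
\[
F^\pm_{\sigma\chi}(a)=(1+o(1))\,\chi(a)\,q^{\mp\frac12a^TQ_\sigma a}\,e^{\ell_\sigma^\pm(a)}
\]
for affine functions $\ell_\sigma^\pm$ that do not depend on $H$. There are $N$ pairs $(\sigma,\chi)$.

\smallskip\noindent\emph{Step 3: a non-zero minor.}
The vectors $m_\sigma=Q_\sigma c_0=m(s_\sigma)$ are distinct. Choose a large integer $R_0$ with all $R_0m_\sigma\in\Gamma^*$. Take the rows and columns
\[
a^\pm=Rc_0\pm(R_0m_\sigma+a),
\]
where $\sigma$ varies and $a$ runs over fixed coset representatives of $\Gamma^*/c(\Lambda_\sigma)$. These choices do not depend on $H$.

Remove the factor $q^{\mp\frac12R^2c_0^TQ_{\sigma'}c_0}$ from the column $(\sigma',\chi)$ of the $N\times N$ matrix $F^\pm$. These factors cancel in~\eqref{eq:lowrank}. Up to a factor depending only on the column, the entry in row $(\sigma,a)$ now grows like $|q|^{-R(R_0m_\sigma+a)\cdot m_{\sigma'}}$. By the Cauchy-Schwarz inequality, if $R_0$ is large, the dominant terms of the determinant are exactly those in which $\sigma'=\sigma$ in every row. After normalising, their sum tends to a product of determinants of character tables, which is non-zero.

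Thus $|\det F^+\det F^-|\ge e^{-CR}$ and all entries are $O(e^{CR})$, with $C$ independent of $H$. For large $H$ the error in~\eqref{eq:lowrank} cannot cancel this determinant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Take the $\gamma_i$ from Lemma~\ref{lem:upper}. By Proposition~\ref{prop:continuation}, each $Z^\gamma$ is a combination of the $Z^{\gamma_j}$ with coefficients rational in $\tq^{\frac12}$ and the $\ee(t\cdot m/\tau)$, $m\in\Gamma$. These coefficients commute with the operators $X$. Substituting into~\eqref{eq:main} and applying $X_+^{\gamma_i}X_-^{\gamma_j}$ gives~\eqref{eq:matrix}.

By~\eqref{eq:main}, $\ind$ satisfies the tetrahedral equations in each of $t^+$ and $t^-$. So for generic $(t_0,\tau)$, Lemma~\ref{lem:upper} shows that the matrix of Lemma~\ref{lem:lower} has rank at most that of $\mathbf I(t_0;\tau)$. Hence $\mathbf I$ is invertible, and by~\eqref{eq:matrix} so are $\mathbf Z$ and $\mathbf B$.

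Finally, \eqref{eq:sym} gives $\mathbf Z(t/\tau;1/\tau)=\mathbf Z(t;\tau)^T$. At the point $(t/\tau,-1/\tau)$, equation~\eqref{eq:matrix} therefore reads
\[
\mathbf I\big(\tfrac t\tau;-\tfrac1\tau\big)=\mathbf Z(-t;-\tau)^T\,\mathbf B(-t;-\tau)\,\mathbf Z(-t;\tau).
\]
Eliminating $\mathbf Z(-t;-\tau)$ between this and~\eqref{eq:matrix} gives~\eqref{eq:modular}.
\end{proof}

\begin{rmk}
The matrices in Theorem~\ref{thm:modular} may degenerate when the edge holonomies are set to $1$. Theorems~\ref{thm:cusped} and~\ref{thm:closed} do not use them, and hold on that locus.
\end{rmk}

\section{Examples}\label{sec:examples}

\subsection{A single tetrahedron}
This example checks the constant in~\eqref{eq:main}. Take $n=1$ and $A=0$, so that $\mathcal B=K$. Theorem~\ref{thm:main} reads
\[
\ind(t,-t;\tau)=-i\,\ee\big(\tfrac{1-2t}{2\tau}\big)\,Z(t;\tau)\,Z(1-t;-\tau).
\]
By~\eqref{eq:gen}, the left-hand side is $(q\,\ee(-t);q)_\infty/(\ee(t);q)_\infty$. The formula for the Fourier transform of Faddeev's function~\cite{AK} is
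\[
Z(t;\tau)=\ee\Big(\frac{t(1+\tau)}{2\tau}-\frac{3+\tau+\tau^{-1}}{24}\Big)\,\Phi_\tau\big(t-\tfrac{1+\tau}2\big)^{-1}.
\]
On the right-hand side the exponential factors multiply to $i$. By~\eqref{eq:product} the dilogarithms give the same quotient of products, so the two sides agree.

\subsection{The figure eight knot}
Let $\alpha$ be the meridian of $4_1$. For the two-tetrahedron triangulation, $\ind^{2k\alpha}_\tri=\sum_l\itet(l-k,l)\itet(l,l-k)$ by~\cite[Sec.~13.2]{CHR}. Hence $A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
\[
Z(t;\tau)=\iint\Phi_\tau(u_1)\Phi_\tau(u_2)\,\ee\Big(\frac{t\cdot u-u_1u_2}{\tau}\Big)\,dz_1dz_2 .
\]
In~\eqref{eq:fox} we can take $f$ to be the identity matrix and $g=A$, which gives $\mathcal B=K_1K_2-1$. With $t=(\frac{1+\tau}2+\theta,\frac{1+\tau}2-\theta)$ and $\theta\in\R$, Theorem~\ref{thm:main} gives
\[
\sum_{k\in\Z}\ee(k\theta)\,\ind_\tri^{2k\alpha}(q)=Z(t;\tau)\,Z(-t;-\tau)-\tq\,Z(t+\one;\tau)\,Z(\one-t;-\tau).
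\]

\section{Open questions}

\begin{enumerate}
\item Is the index of a closed manifold independent of the choice of efficient filling? Can Theorem~\ref{thm:closed} be used to transfer invariance from state integrals to the index?
\item Is there a canonical matrix of blocks, with controlled poles, that factorises $\mathbf Z$ and is orthogonal for $\mathbf B$? By~\eqref{eq:matrix}, such a matrix would also factorise the index.
\item State integrals are expected to be Borel sums of perturbative series, as proved for $4_1$ and $5_2$ in~\cite{FW}. Does~\eqref{eq:matrix} then identify the coefficients of the index with Stokes constants, as conjectured in~\cite{GGM2}?
\item Can~\eqref{eq:modular} be used to recover the volume of a closed hyperbolic manifold from the behaviour of its index as $q\to1$?
\end{enumerate}

\end{document}
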